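# A Ratner theorem for the absolute period foliation of every stratum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the closure of every leaf of the absolute period foliation, in every component of every stratum of holomorphic 1-forms. Either the leaf is a closed algebraic subvariety, or it is dense in a component of the locus cut out by its area and its closed period group inside the smallest invariant subvariety containing it. The same holds for the rel foliation of any invariant subvariety whose rel space is defined over ℚ. This answers two questions of Winsor.

## 1. Introduction

Let $G=\mathrm{GL}^+(2,\mathbb R)$. An *invariant subvariety* is a $G$-orbit closure in a stratum of holomorphic 1-forms $(X,\omega)$. It is algebraic, and linear in period coordinates [EM, EMM, Fi1]. We identify it with its normalization, which is smooth and properly immersed in the stratum.

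Let $\Sigma$ be the zero set of $\omega$, and let $\pi:H^1(X,\Sigma;\mathbb R)\to H^1(X;\mathbb R)$ be the projection. An invariant subvariety $M$ is locally modelled on $TM\otimes\mathbb C$, where $TM\subset H^1(X,\Sigma;\mathbb R)$. Its *rel space* is $R=TM\cap\ker\pi$. Its *leaves* are obtained by moving in $M$ with the absolute periods fixed. For a stratum, these are the leaves of the absolute period foliation. A union of leaves is called *saturated*.

The area $a$ and the closure $\Lambda\subset\mathbb C$ of the group of absolute periods are constant on each leaf. Let $M_a\subset M$ be the locus of area $a$. Let $M_a^\Lambda\subset M_a$ be the locus where the absolute periods lie in $\Lambda$ and meet every component of $\Lambda$.

### Previous results

Calsamiglia, Deroin and Francaviglia [CDF] classified leaf closures in the principal stratum, building on [Mc, Ka]. Ygouf [Yg] proved that in a rank one invariant subvariety the leaves are all closed or all dense in their area loci. Ergodicity and the existence of dense leaves were established in various settings in [Mc, CDF, Ha, HW, W1, CW].

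For general strata, the best result I know is Winsor's [W2, Theorem 1.1]. Let $g\ge3$, and let $\mathcal C$ be a connected stratum with at least two zeros, or the nonhyperelliptic component of $\Omega\mathcal M_g(g-1,g-1)$ with $g$ even. Then, *outside a proper subvariety*, leaf closures are components of the loci $\mathcal C_a^\Lambda$. That theorem does not treat spin components, hyperelliptic components, or the leaves inside the exceptional subvariety.

### New results

**Theorem A.** *Let $M$ be any component of any stratum or, more generally, any invariant subvariety whose rel space is defined over $\mathbb Q$. Let $L$ be any leaf of $M$, with area $a$ and closed period group $\Lambda$. Then $N=\overline{G\cdot L}$ is a saturated invariant subvariety, and exactly one of the following holds.*

1. *Every leaf of $N$, including $L$, is a closed algebraic subvariety.*
2. *$\Lambda$ is not discrete, and $\overline L$ is a connected component of $N_a^\Lambda$. In particular, $\overline L=N_a$ if $\Lambda=\mathbb C$.*

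*Case 1 occurs exactly when the factor of the Jacobian attached to $N$ (see §4) is constant along the leaves of $N$.*

The hypothesis holds for every invariant subvariety defined over $\mathbb Q$. So the theorem also covers Prym loci, and the loci of orientation double covers of all strata of quadratic differentials.

**Corollary B.** *Let $\mathcal C$ be any component of a stratum with at least two zeros, and let $L$ be an absolute period leaf.*

1. *$\overline L$ is a properly immersed real-analytic suborbifold.*
2. *If $\Lambda=\mathbb C$ and $L$ is not closed, then $\overline L=\overline{\mathrm{SL}(2,\mathbb R)\cdot L}$.*
3. *If $g\ge3$, there is a finite union $\mathcal V$ of proper invariant subvarieties, depending only on $\mathcal C$, such that $\overline L$ is a component of $\mathcal C_a^\Lambda$ whenever $L\not\subset\mathcal V$.*

Parts 1 and 2 answer Questions 1.7 and 1.8 of [W1]. Part 3 extends the theorem of [W2] to all components, and Theorem A describes the leaves inside $\mathcal V$. We do not list the saturated invariant subvarieties, and the proof does not need such a list. See [AW, Ya] for restrictions on them.

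### Method

We sort the possible $N$ by their cylinder decompositions (§3). In the simplest case a norm estimate in a number field shows that the leaves are algebraic (§4). In the hardest case we construct closed leaves with arithmetic monodromy, and use their holonomy to move all other leaves (§7).

The use of abelian unipotent groups, and of a bootstrap toward more generic periods, comes from [W2]. There the holonomy is built from explicit saddle connection configurations, which are not available in an unknown $N$. Our rank two argument follows an idea of [Mc], and the twisting argument of §5 is in the spirit of [HW, Yg].

## 2. Background

We label the zeros and fix a level 3 structure, so that all spaces are manifolds. Then $\ker\pi=\mathbb R^\Sigma/\mathbb R$ is a trivial bundle. Let $N$ be an invariant subvariety with rational rel space $R$, and put $E=\pi(TN)$. Let $P\subset G$ be the group of upper triangular matrices with positive diagonal. We use the following results.

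**(F1)** [EM, EMM] There are countably many invariant subvarieties. Every closed $P$-invariant set is a finite union of them.

This passes to finite covers and normalizations by induction on dimension. Indeed, the boundary of a closed $P$-invariant set maps into a proper subvariety, whose preimage does not disconnect.

**(F2)** [AEM, Wr1, Fi2, Fi3] The space $E$ is symplectic, of dimension $2k$, where $k$ is the *rank*. The field of definition $K$ of $TN$ is a totally real number field. The Galois conjugates of $E$ form a direct sum $\widehat E=\bigoplus_\sigma E^\sigma$, which is a rational sub-Hodge structure of $H^1$. The monodromy of $N$ is Zariski dense in $\mathrm{Sp}(E)$.

In particular, if $E$ contains a nonzero rational vector, then $K=\mathbb Q$.

We write $\xi+i\eta$ for the relative class of $\omega$, and put
$$p=(x,y)=(\pi\xi,\pi\eta)\in E^2,\qquad \Pi=\operatorname{span}(x,y),\qquad a=\langle x,y\rangle .$$
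Orthogonal complements are taken in $E$. Note that $\Lambda\neq\mathbb C$ if and only if $\Pi$ contains a nonzero rational vector, and $\Lambda$ is discrete if and only if $\Pi$ is rational.

**(F3)** There is a finite union $\mathcal B$ of proper invariant subvarieties of $N$ such that the monodromy of every closed $G$-orbit outside $\mathcal B$ is Zariski dense in $\mathrm{Sp}(\Pi^\perp)$.

Indeed, by [EFW, Theorems 1.2 and 1.3] the algebraic hull of such an orbit on $E$ is $\mathrm{Sp}(\Pi)\times\mathrm{Sp}(\Pi^\perp)$, and the hull lies in the Zariski closure of the monodromy.

### Conventions

A point is *generic* if its $G$-orbit is dense in $N$. A leaf is *generic* if it contains a generic point. By (F1), Baire's theorem and analyticity, a nongeneric leaf lies in a proper invariant subvariety.

A *chart* is a convex period coordinate neighbourhood $O_1\times O_2\ni(\xi,\eta)$ on which a triangulation by saddle connections persists. In a chart the horizontal measured foliation depends only on $\eta$, and the vertical one only on $\xi$. The *plaques* are the fibres of the map to $E^2$, and the *transversal* is its image.

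For $u\in H^1$, let $u^2$ be the operator $v\mapsto\langle v,u\rangle u$, and put $u\cdot w=(u+w)^2-u^2-w^2$. This identifies $\operatorname{Sym}^2E$ with $\mathfrak{sp}(E)$. If $A$ is isotropic, then $SS'=0$ for all $S,S'\in\operatorname{Sym}^2A$.

**Lemma 2.1.** *Consider the flat bundle on $N$ associated with an algebraic representation of $\mathrm{Sp}(E)$. Let $F_q$ be a $P$-equivariant family of subspaces of its fibres. Assume either*

* *(i) every $q$ has a neighbourhood on which $F_{q'}\supseteq F_q$; or*
* *(ii) every $q$ has a neighbourhood on which $F_{q'}\subseteq F_q$.*

*Then $F_q$ is $\mathrm{Sp}(E)$-invariant at every generic point. In case (i), its dimension there is maximal.*

*Proof.* Consider the set where $\dim F_q$ is maximal in case (i), or minimal in case (ii). It is nonempty, open and $P$-invariant, and $F$ is flat on it. By (F1) its complement is a finite union of proper invariant subvarieties. So it contains all generic points, it is connected, and its fundamental group surjects onto $\pi_1(N)$. Now use Zariski density of the monodromy. ∎

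## 3. Cylinders

Let $q\in N$ be horizontally periodic, with core curves $\gamma_i$, circumferences $c_i$ and heights $h_i$. The dual classes $\gamma_i^*\in H^1(X,\Sigma;\mathbb Z)$ form a basis of the classes vanishing on all horizontal saddle connections. Signs are chosen so that $\eta=\sum h_i\gamma_i^*$ and $\langle v,\pi\gamma_i^*\rangle=v(\gamma_i)$.

For a real vector $m=(m_i)$ put
$$t(m)=\sum m_ic_i\gamma_i^*,\qquad D(m)=\sum m_i(\pi\gamma_i^*)^2 ,$$
and define
$$T=TN\cap\operatorname{span}(\gamma_i^*),\qquad J=\{m:t(m)\in T\}.$$
Twisting the $i$-th cylinder by $m_i$ full turns changes $\xi$ by $t(m)$. For integral $m$ this is a Dehn multitwist, acting on cohomology by $1\pm D(m)$.

The space $J$ is rational. Indeed, by [Wr2, Corollary 3.4] it contains the smallest rational subspace containing the vector of moduli $(h_i/c_i)$, and we may apply this to a generic choice of heights in $T$.

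Put two cylinders in the same *class* $C$ if the functionals $\gamma_i/c_i$ agree on $E$. Define $\alpha_C\in E$ by $\langle v,\alpha_C\rangle=v(\gamma_i)/c_i$ for $v\in E$ and $i\in C$. Let $m_C$ be the part of $m$ supported on $C$, and put $a_C(m)=\sum_{i\in C}m_ic_i^2$. The next lemma is essentially in [Wr2, MW].

**Lemma 3.1.** *We have $J=\bigoplus_C J_C$, where $J_C$ is rational and supported on $C$, and $a_C$ is nonzero on $J_C$. For $m\in J$, the operator $D(m)$ preserves every $E^\sigma$, and*
$$\pi t(m)=\sum_C a_C(m)\alpha_C,\qquad D(m)|_E=\sum_C a_C(m)\alpha_C^2 .$$
*In particular, the $\alpha_C$ span the isotropic subspace $A_q=\pi(T)$.*

*Proof.* Vary $\xi$ in a chart. Then $T$ is unchanged, while $J$ moves continuously through rational subspaces and so is constant. Hence $J$ is invariant under the diagonal matrices $(v(\gamma_i)/c_i)_i$ for $v\in E$. These are constant on classes and separate them, which gives the decomposition. The vector of moduli shows that $a_C\ne0$ on $J_C$.

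For $m\in J_C$ and $v\in E$ we have $\langle v,\pi t(m)\rangle=a_C(m)\langle v,\alpha_C\rangle$ and $D(m)v=\langle v,\alpha_C\rangle\pi t(m)$. This proves the formulas. For rational $m$, Galois conjugation shows that $D(m)$ preserves each $E^\sigma$. Such $m$ span $J$. ∎

**Definition.** The surface $q$ is *linked* if the $\alpha_C$ are linearly dependent. It is *irrational* if, for some $C$, there is $m\in J_C$ with $a_C(m)=0$ and $D(m)|_{\widehat E}\neq0$. The variety $N$ is *tame* if it contains no linked or irrational surface.

If $N$ is tame, Lemma 3.1 gives
$$t(m)\in R\ \Longrightarrow\ D(m_C)|_{\widehat E}=0\quad\text{for every class }C. \tag{1}$$

**Lemma 3.2.** *If $N$ contains an irrational surface, then $K\neq\mathbb Q$. If $N$ contains a linked surface, then $K=\mathbb Q$ and $k\ge2$.*

*Proof.* If $K=\mathbb Q$ then $\widehat E=E$, so Lemma 3.1 excludes irrational surfaces.

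A relation among the $\alpha_C$ gives $m\in J$ with $t(m)\in R$ and some $a_C(m)\ne0$. Since $R\cap\operatorname{span}(\gamma_i^*)$ is rational, we may take $t(m)$ rational. Then $\pi t(m_C)$ is a nonzero rational vector of $E$, so $K=\mathbb Q$. Distinct $\alpha_C$ are not proportional, so $k\ge2$. ∎

Let $\mathcal P_j$ be the set of horizontally periodic $q\in N$ with $\dim A_q=j$.

**Lemma 3.3.**

* *(a) $\mathcal P_j$ is dense in $N$ for $1\le j\le k$.*
* *(b) Given a chart and a Lagrangian $A'\subset E$, some $q\in\mathcal P_k$ in the chart has $A_q\cap A'=0$.*
* *(c) If $N$ contains a linked surface, then so does $\mathcal P_k$.*

*The same statements hold for the vertical direction.*

*Proof.* We first follow [Wr2, §8]. Every horocycle orbit closure contains a horizontally periodic surface [SW]. Choose $q$ with the most cylinders among all horizontally periodic surfaces or, for (c), among all linked ones.

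Suppose $A_q$ is not Lagrangian, and take $v\in TN$ with $\pi v\in A_q^\perp\setminus A_q$. On $(\xi,\eta+\varepsilon v)$ the old cylinders remain horizontal. They do not fill the surface, since $v\notin T$. They persist on a periodic surface in the horocycle orbit closure, with the same areas and the same linear relations on $E$. That surface has more cylinders, a contradiction. This proves (c), and shows $\mathcal P_k\ne\emptyset$.

Next take $q\in\mathcal P_k$, and perturb $\xi$ so that there is no vertical saddle connection. Retain $j$ classes with independent $\alpha_C$, and multiply the heights of all other cylinders by $\varepsilon\to0$. By Lemma 3.1 this path stays in $N$. It does not change the vertical foliation, which is minimal.

Each vertical separatrix therefore has an initial segment reaching the middle curve of a retained cylinder. For some $\delta>0$, the strips of horizontal radius $\delta$ along these segments meet no further zeros. So every saddle connection on the deformed surfaces either has horizontal length at least $\delta$, or reaches such a middle curve. Hence the path stays in a compact set, and any limit point lies in $\mathcal P_j$.

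The set $\mathcal P_j$ is $P$-invariant and contains a slice $O_1\times\{\eta\}$. Such a slice lies in no proper complex subvariety, so (a) follows from (F1).

For (b), let $F_q\subset\bigwedge^kE$ be the span of the lines $\bigwedge^kA_{q'}$ for $q'\in\mathcal P_k$ in a sufficiently small neighbourhood of $q$. This span stabilizes as the neighbourhood shrinks, and is nonzero by (a). By Lemma 2.1(ii), at a generic point it contains $\bigwedge^kA$ for every Lagrangian $A$. So it is not annihilated by the wedge product with $\bigwedge^kA'$. ∎

## 4. Closed leaves

Let $\mathfrak H$ be the Siegel space of $\widehat E$. Let $\Gamma$ be the level 3 subgroup of $\mathrm{Sp}(\widehat E\cap H^1(X;\mathbb Z))$. Let $\Omega$ be the space of pairs consisting of $\tau\in\mathfrak H$ and a nonzero class of type $(1,0)$ for $\tau$.

By (F2), $\widehat E$ defines a factor of the Jacobian. This factor, together with $\omega$, gives an algebraic map
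$$\Phi:N\to\Omega/\Gamma .$$
Each connected component of a fibre of $\Phi$ lies in a leaf. Put $\widehat N=N\times_{\Omega/\Gamma}\Omega$. It carries a period map $\tau:\widehat N\to\mathfrak H$.

**Lemma 4.1.** *Let $\widehat L\subset\widehat N$ be a connected lift of a leaf $L$. The closure of $\tau(\widehat L)$ is an irreducible analytic subset of $\mathfrak H$. If it is compact, then $\tau$ is constant on $\widehat L$, and $L$ is a closed algebraic subvariety.*

*Proof.* Embed $N$ as a Zariski open subset of a variety $N'$ to which $\Phi$ extends as a proper map. Pull back to obtain a proper map $\widehat N'\to\Omega$.

Let $Y\subset\widehat N'$ be the analytic set where the absolute class equals that of $\widehat L$. Then $Y\cap\widehat N$ is smooth, and $\widehat L$ is one of its connected components. So the closure of $\widehat L$ is an irreducible component of $Y$. Remmert's proper mapping theorem gives the first claim.

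A compact irreducible analytic subset of $\mathfrak H$ is a point. In that case $L$ is a component of a fibre of $\Phi$. ∎

Call a leaf *isotrivial* if $\tau$ is constant on its lifts. Call $N$ isotrivial if all its leaves are.

The union of the isotrivial leaves is closed, by continuity and analytic continuation along leaves. It is also $G$-invariant: a fixed element of $G$ distorts Hodge norms by a bounded factor, so Lemma 4.1 applies. Hence **if one generic leaf is isotrivial, or a dense set of leaves is, then $N$ is isotrivial.**

**Proposition 4.2.** *If $N$ is tame, then $N$ is isotrivial.*

*Proof.* Let $q$ be horizontally periodic, with $\xi$ and $\eta$ defined over $K$. Work on the universal cover $\widetilde L$ of its leaf, where cohomology is trivialized. Let $L^\circ\subset\widetilde L$ be the set of horizontally periodic surfaces. For $q'\in L^\circ$ and a line $\ell\subset E$, put
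$$D_\ell(q')=\sum_{i\in C}\frac{h_i}{c_i}(\pi\gamma_i^*)^2\Big|_{\widehat E}$$
if $q'$ has a class $C$ with $\alpha_C\in\ell$. Otherwise put $D_\ell(q')=0$.

*Step 1: $L^\circ$ is open, and each $D_\ell$ is locally constant on it.*

Let $q'=(X,\omega)\in L^\circ$, and let $Y$ be the $\delta$-neighbourhood of its horizontal saddle connections. On $Y$ we have $\operatorname{Im}\omega=df$, where $f$ vanishes on those saddle connections.

Nearby points of the leaf have the form $\omega+d\varphi$. Here $\varphi$ is supported in small discs in $Y$ about the zeros, and equals $r(z)$ near the zero $z$, for some small $r\in R\otimes\mathbb C$. Nothing changes outside $Y$. Inside $Y$, the horizontal leaves lie in level sets of $f+\operatorname{Im}\varphi$. So the new surface is horizontally periodic.

Fix $v\in\widehat E$. The number $\langle v,D_\ell v\rangle$ is the sum, over the class, of the cylinder areas multiplied by $(v(\gamma_i)/c_i)^2$. These factors are bounded near $q'$ independently of $\delta$, as one sees by representing $v$ by a smooth form vanishing near $\Sigma$. Since $Y$ has area $O(\delta)$, the function $D_\ell$ is continuous at $q'$.

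A horizontal saddle connection from $z$ to $z'$ on the new surface forces $\operatorname{Im}r(z)=\operatorname{Im}r(z')$. So, off finitely many real hyperplanes in $R\otimes\mathbb C$, every element of $R$ vanishes on all horizontal saddle connections. There $R\subset T$, and (1) shows that $D_\ell$ is locally constant. Continuity completes Step 1.

*Step 2: circumferences are bounded on the component of $L^\circ$ containing $q$.*

By tameness, $D(J_C)|_{\widehat E}$ is a rational line for each class $C$ of $q$. For each of the finitely many $\ell$ with $D_\ell(q)\ne0$, we may therefore write $D_\ell(q)=\mu_\ell S_\ell$, with $S_\ell$ rational and $0<\mu_\ell\in K$.

Let $q'$ lie in the component, and let $i$ be a cylinder of $q'$, with class $C$ and line $\ell$. By Step 1, $D_\ell(q')=\mu_\ell S_\ell$. We keep $\eta$ for the class at $q$, and use the cylinders of $q'$ to form the polytope
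$$\Big\{t=\sum t_j\gamma_j^*\in\eta+R:\ t_j\ge0\Big\}.$$
It is compact, because $\sum t_jc_j=a$ on it. It contains the heights of $q'$, so it has a vertex $t$ with $t_i>0$.

This vertex is the unique element of $\eta+R$ vanishing on a certain set of arcs between zeros: the horizontal saddle connections, and cross-cuts of the cylinders with $t_j=0$. Thus $r=t-\eta$ is the unique solution in $R$ of equations of the form $r(z')-r(z)=-\eta(s)$. There are only finitely many possible sets of left-hand sides, and all are rational. Hence the $t_j$ lie in a finitely generated subgroup of $K$ that does not depend on $q'$. So do the $c_j$, which are absolute periods.

Put $u=(t_j/(\mu_\ell c_j))_{j\in C}\in J_C$. By (1), $D(u)|_{\widehat E}=S_\ell$. No other element of $J_C$ satisfies this equation and vanishes wherever $u$ does. Indeed, the difference $m$ would have $t(m)\in R$, contradicting the uniqueness of $t$. So $u$ is the unique solution of a rational linear system, and is **rational**.

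Now
$$\sum_{j\in C}u_jc_j^2=b,\qquad\text{where } b=\langle x,S_\ell x\rangle\in K .$$
Since $K$ is totally real and $u_j\in\mathbb Q_{\ge0}$, we have $0<u_i\sigma(c_i)^2\le\sigma(b)$ for every embedding $\sigma$. Writing $\mathrm{Nm}$ for the absolute value of the norm, we get
$$\mathrm{Nm}(u_ic_i)\,\mathrm{Nm}(c_i)\le \mathrm{Nm}(b).$$
Both $u_ic_i=t_i/\mu_\ell$ and $c_i$ are nonzero elements of a fixed finitely generated subgroup of $K$. So their norms are at least a fixed $\kappa>0$. Therefore
$$u_i^{[K:\mathbb Q]}=\frac{\mathrm{Nm}(u_ic_i)}{\mathrm{Nm}(c_i)}\ge\frac{\kappa^2}{\mathrm{Nm}(b)} .$$
Since $c_i^2\le b/u_i$, this proves Step 2.

*Step 3: conclusion.*

A limit of horizontally periodic surfaces with bounded circumferences is horizontally periodic. So $L^\circ=\widetilde L$, and $D=\sum_\ell D_\ell$ is constant on $\widetilde L$. Applying Cauchy–Schwarz on each cylinder to the harmonic representative of $v\in\widehat E$ bounds the Hodge norm from below:
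$$\|v\|_{q'}^2\ge\sum_i\frac{h_i}{c_i}v(\gamma_i)^2=\langle v,Dv\rangle\qquad(q'\in\widetilde L).$$
If $q\in\mathcal P_k$, Lemma 3.1 shows that the null space of the right-hand side is $\bigoplus_\sigma A_q^\sigma$.

By Lemma 3.3, any chart contains a point $(\xi,\eta)$ that is periodic in both directions, with transverse Lagrangians. Perturbing the heights in both directions, we may take $\xi$ and $\eta$ defined over $K$. The two lower bounds then add up to a positive definite form on $\widehat E$.

All Hodge norms on $\widehat E$ have the same determinant. So along this leaf they stay in a compact set, and the leaf is isotrivial by Lemma 4.1. Such leaves meet every chart, so $N$ is isotrivial. ∎

## 5. Reduction to a local statement

The remaining work is the following proposition.

**Proposition 5.1.** *Suppose $N$ is not isotrivial. Let $L$ be a generic leaf, with invariants $a$ and $\Lambda$. Then $\Lambda$ is not discrete, and $\overline L$ has nonempty interior in $Z=N_a^\Lambda$.*

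By Proposition 4.2 and Lemma 3.2 there are two cases:

* $K\ne\mathbb Q$, and $N$ contains an irrational surface;
* $K=\mathbb Q$, $k\ge2$, and $N$ contains a linked surface.

**Lemma 5.2.** *Suppose $K=\mathbb Q$ and $k\ge2$. If every automorphism of $\mathbb C$ preserves the pair $\{\Pi_{\mathbb C},\Pi^\perp_{\mathbb C}\}$ at $q$, then $q$ is not generic.*

*Proof.* Let $\iota_q$ be the involution equal to $1$ on $\Pi$ and $-1$ on $\Pi^\perp$. By hypothesis it spans a rational line, so $\lambda\iota_q$ is integral for some real $\lambda\ne0$. The set of $q'$ for which $\lambda\iota_{q'}$ is integral is closed and $G$-invariant. It is proper, since it involves only countably many planes. ∎

In both cases, then, a generic leaf has nondiscrete $\Lambda$. After applying an element of $G$, we assume that $\Lambda=\mathbb C$ or $\Lambda=\mathbb R+i\mathbb Z$. Then $Z$ is a closed saturated submanifold. Locally it is given by $\langle x,y\rangle=a$, together with the condition that $y$ is constant when $\Lambda=\mathbb R+i\mathbb Z$.

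For any leaf $L'$, the set $\overline{GL'}$ is saturated. By (F1) it is a finite union of invariant subvarieties. One of them contains the connected analytic manifold $L'$, so $\overline{GL'}$ is a single invariant subvariety. Its rel space is again $R$.

Call a point of $Z$ *good* if its leaf is generic and its closed period group is exactly $\Lambda$. In a chart, the other points of $Z$ are those satisfying one of countably many conditions of the following two kinds.

* $x,y\in E'$, where $E'\subsetneq E$ is the symplectic subspace belonging to a branch of a proper saturated invariant subvariety.
* $v\wedge x\wedge y=0$, for a nonzero rational $v\in E$. This kind is used only when $\Lambda=\mathbb C$, and occurs only when $k\ge2$.

For $\Lambda=\mathbb R+i\mathbb Z$, a point with smaller period group has rational $\Pi$, so it is of the first kind by Lemma 5.2. Each condition is algebraic over $\overline{\mathbb Q}$ and cuts out a submanifold of codimension at least two in $Z$. Hence **the good points of each component of $Z$ form a dense connected set.**

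### Proof of Theorem A, assuming Proposition 5.1

As just explained, $N=\overline{GL}$ is a saturated invariant subvariety with the same rational rel space as $M$. The leaf $L$ is the image of a generic leaf of its normalization. The normalization map is proper, so we may work there.

If $N$ is isotrivial, Lemma 4.1 gives case 1.

Otherwise, let $L'$ be the leaf of a good point of $Z$. The interior of $\overline{L'}$ in $Z$ is nonempty, so it meets $L'$. It is saturated, so it contains $L'$. It follows that $\overline L$ meets the set of good points in a relatively open and closed subset. Hence $\overline L$ is the component of $Z$ containing $L$, which is case 2.

In case 2, $\dim Z>\dim L$, so $L$ is not closed. The two cases are therefore exclusive. ∎

### Proof of Proposition 5.1 when $K\neq\mathbb Q$

Here $\Lambda=\mathbb C$. Take an irrational surface and a class $C$ witnessing this. The hyperplane $\ker a_C\subset J_C$ is not rational, since otherwise Galois conjugation would make $D(m)|_{\widehat E}$ vanish on it.

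On every nearby surface $q'\in N$, the cylinders of $C$ persist and are parallel. Twisting them by $m\in J_C$ stays in $N$ and sends the periods $p'$ to $(1+a_C(m)\alpha_C^2)p'$. This defines a continuous map to $N$ from the quotient of $J_C$ by a rational lattice. The image of $\ker a_C$ is dense in this torus and is mapped into the leaf of $q'$. So the closure of that leaf contains all these twists.

Let $F_q\subset\mathfrak{sp}(E)$ be the span of those $S$ for which, in some chart around $q$, the local flow $e^{tS}$ on the transversal preserves every closed saturated set. We have shown that $F$ is nonzero somewhere. By Lemma 2.1(i) and simplicity of $\mathfrak{sp}(E)$, we have $F_q=\mathfrak{sp}(E)$ at generic points.

Composing finitely many such flows at a generic point of $L$ shows that $\overline L$ contains a neighbourhood of that point in $N_a$. ∎

## 6. A Lie algebra lemma, and rank two

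From now on $K=\mathbb Q$ and $k\ge2$. The following computation is of the kind used in [Ka, CDF].

**Lemma 6.1.** *Let $q\in Z$ be good and generic. Let $\mathfrak l\subset\mathfrak{sp}(E)$ be a rational Lie subalgebra containing $\mathfrak s=\operatorname{Sym}^2\Pi^\perp$. Then $\mathfrak lp$ contains the tangent space at $p$ to the transversal of $Z$.*

*Proof.* The isotypic decomposition of $\mathfrak{sp}(E)$ under $\mathfrak s$ is $\operatorname{Sym}^2\Pi\oplus(\Pi\cdot\Pi^\perp)\oplus\mathfrak s$. So
$$\mathfrak l=\mathfrak l_0\oplus (W\cdot\Pi^\perp)\oplus\mathfrak s$$
for subspaces $\mathfrak l_0\subset\operatorname{Sym}^2\Pi$ and $W\subset\Pi$. Taking brackets shows that $\mathfrak l_0$ preserves $W$ and contains $w^2$ for all $w\in W$.

If $W=\Pi$, then $\mathfrak l=\mathfrak{sp}(E)$ and we are done.

If $W=0$, every Galois conjugate of $\mathfrak s_{\mathbb C}$ is a simple ideal of $\mathfrak l_{\mathbb C}$. So it equals $\mathfrak s_{\mathbb C}$ or $\operatorname{Sym}^2\Pi_{\mathbb C}$. This contradicts Lemma 5.2.

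Suppose $W$ is a line. Any $\mathfrak l$-invariant complex line is killed by $\mathfrak s$ and by the nilpotent elements of $W\cdot\Pi^\perp$, so it equals $W_{\mathbb C}$. Hence $W$ is rational. Since $\Pi$ is not rational, $\Lambda=\mathbb R+i\mathbb Z$ and $W=\mathbb Ry$. The vectors $y^2p=(ay,0)$ and $(y\cdot u)p=(au,0)$, for $u\in\Pi^\perp$, span $y^\perp\times0$. This is the required tangent space. ∎

### Proof of Proposition 5.1 when $k=2$

The projection $\mathrm{per}:\Omega\to E^2$ is a submersion whose fibres are upper half-planes. The generic leaf $L$ is not isotrivial. By Lemma 4.1, the image of $\widehat L$ is therefore dense in the fibre over $p$. Also $\Phi$ is dominant, since it is nonconstant along $L$ and $\mathrm{per}\circ\Phi$ is locally a submersion.

The stabilizer of $p$ in $\mathrm{Sp}(E)$ is $H=\mathrm{Sp}(\Pi^\perp)$. By Ratner's theorem [Ra] and [Sh, Proposition 3.2], $\overline{\Gamma H}=\Gamma H'$ for a connected group $H'\supset H$ with rational Lie algebra. By Lemma 6.1, $\overline{\Gamma p}$ contains a neighbourhood $U$ of $p$ in the transversal of $Z$. So $Z'=\mathrm{per}^{-1}(U)$ lies in the closure of the preimage of $\Phi(L)$ in $\Omega$.

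A dominant algebraic map is a locally trivial topological fibration over a nonempty Zariski open set [Ve, Corollaire 5.1]. Let $Y$ be such a set for $\Phi$. Since $\Phi$ commutes with scaling, we may take $Y$ invariant under scaling. The tangent spaces of $\mathbb R_{>0}Z'$ span those of $\Omega$ over $\mathbb C$, so $\mathbb R_{>0}Z'$ lies in no proper analytic subset. Hence $Z'$ meets the preimage of $Y$.

Choose a small ball $B\subset\Omega$ over $Y$ that meets $Z'$. Choose continuous sections $s_1,\dots,s_n:B\to N$ of $\Phi$ that together meet every component of every fibre over $B$. Each such component lies in a leaf. So the closed sets $s_j^{-1}(\overline L)$ cover $B\cap Z'$, and one of them has interior in $Z'$.

Thus the periods of points of $\overline L$ fill an open subset of a transversal of $Z$. Since $\overline L$ is saturated, it has interior in $Z$. ∎

## 7. Rank at least three

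Assume that $K=\mathbb Q$, that $k\ge3$, and that $N$ contains a linked surface.

### 7.1. Leaves with arithmetic monodromy

We use the criterion of Singh and Venkataramana [SV, Theorem 1.2]. Let $\Delta$ be a Zariski dense subgroup of the integral points of a rational symplectic group. Suppose $\Delta$ contains three transvections whose directions span a three-dimensional nonisotropic space $W$. Suppose the group generated by their restrictions to $W$ contains a nontrivial element of the unipotent radical of $\mathrm{Sp}(W)$. Then $\Delta$ has finite index.

**Lemma 7.1.** *Let $\Delta$ be Zariski dense in an integral symplectic group. Suppose it contains a nontrivial transvection. Suppose it also contains $1+S$ and $1+S'$, where $S,S'\in\operatorname{Sym}^2B$ are linearly independent and $B$ is isotropic. Then $\Delta$ has finite index.*

*Proof.* Let $\mathcal T$ be the set of rational vectors $e\neq0$ such that $1+\lambda e^2\in\Delta$ for some $\lambda\neq0$. It is nonempty and $\Delta$-invariant, hence Zariski dense.

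Two linear maps whose values at every vector are dependent are either proportional or have the same one-dimensional image. Two elements of $\operatorname{Sym}^2B$ with the same one-dimensional image are proportional. So $Se$ and $S'e$ are independent for some $e$, and hence for some $e\in\mathcal T$.

Choose a nontrivial integer combination $S_0$ of $S$ and $S'$ with $\langle S_0e,e\rangle=0$. Then $e'=(1+S_0)e$ lies in $\mathcal T$ and is orthogonal to $e$. It is independent of $e$, because $S_0$ is nilpotent and $S_0e\ne0$.

Two such commuting transvections suffice, as observed in [BDN]. Choose $f\in\mathcal T$ orthogonal to neither $e$ nor $e'$. Rescale $e'$ so that $\langle f,e\rangle=\langle f,e'\rangle$. The radical of $W=\operatorname{span}(e,e',f)$ is spanned by $e-e'$. For suitable $\lambda\ne0$, both factors of $(1+\lambda e^2)(1-\lambda e'^2)$ lie in $\Delta$. This product fixes $e$ and $e'$, and sends $f$ to $f+\lambda\langle f,e\rangle(e-e')$. So the criterion applies. ∎

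For $q\in N$, let $\Gamma_q\subset\mathrm{Sp}(\Pi^\perp)$ be the monodromy group of loops in the leaf of $q$. Such loops act trivially on $\Pi$.

**Proposition 7.2.** *There are a chart $O_1\times O_2$, a rational $\eta\in O_2$, and a dense set of rational $\xi\in O_1$, such that $\Gamma_{(\xi,\eta)}$ has finite index in $\mathrm{Sp}(\Pi^\perp\cap H^1(X;\mathbb Z))$.*

*Proof.* By Lemma 3.3(c), choose a linked surface with Lagrangian $A=A_q$. A minimal relation $\sum\varepsilon_C\alpha_C=0$ has at least three terms, so $\sum\varepsilon_C\alpha_C^2\ne0$. By Lemma 3.1 there is therefore $r=\sum r_i\gamma_i^*\in R$ such that
$$Q=D\big((r_i/c_i)_i\big)\big|_E\ne0 .$$
We may take $r$ rational. We have $Qx=Qy=0$.

Put $D=D\big((h_i/c_i)_i\big)|_E$. Then $Dx=y$ and $Dy=0$. So $D_0=D-y^2/a$ vanishes on $\Pi$ and agrees with $D$ on $\Pi^\perp$. Both $Q$ and $D_0$ lie in $\operatorname{Sym}^2B$, where $B=A\cap x^\perp\subset\Pi^\perp$ has dimension $k-1\ge2$.

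Choose $t\in T$ with $b=\pi t\in B$ and $b^2\notin\mathbb RQ$. Along the path $\eta+st$, the area and $Q$ are constant, while $D_0$ is quadratic in $s$ with leading coefficient $-b^2/a$. So $Q$ and $D_0$ are independent for some choice of heights. This is an open condition. We may therefore fix a rational $\eta$ and a chart such that they are independent for all $\xi\in O_1$.

By Lemma 3.3(a), the set of $\xi\in O_1$ for which the vertical direction is periodic, with classes spanning a plane, is dense. Perturbing the widths of the vertical cylinders, we may also require that $\xi$ be rational. We may further require $(\xi,\eta)\notin\mathcal B$, since $\mathcal B$ meets $O_1\times\{\eta\}$ in a closed nowhere dense set.

Fix such a point $q=(\xi,\eta)$. It is square-tiled, so its $G$-orbit is closed. Let $\Delta_q$ be the monodromy on $\Pi^\perp$ of loops in this orbit. We have four facts.

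* $\Delta_q$ is Zariski dense, by (F3).
* The horizontal horocycle through $q$ closes up, so $1+nD_0\in\Delta_q$ for some $n>0$.
* The vertical analogue of $D$ has rank two on $E$ and rank one on $\Pi$, hence rank one on $\Pi^\perp$. So the vertical horocycle gives a transvection in $\Delta_q$.
* Twisting the horizontal cylinders in the direction $r$ stays in the leaf, and closes up because the $r_i/c_i$ are rational. So $1+n'Q\in\Gamma_q$ for some $n'>0$.

Moreover, $\Delta_q$ normalizes $\Gamma_q$. Let $g_sq$, $0\le s\le1$, be a loop with $g_0=1$, and let $\lambda$ be a loop at $q$ in the leaf. The homotopy $g_s\lambda$ identifies the conjugate of $\lambda$ by the first loop with $g_1\lambda$. This is again a loop in the leaf of $q$.

By Lemma 7.1, the group $\Gamma_q\Delta_q$ has finite index in the integral symplectic group. It is thus a lattice in $\mathrm{Sp}(2k-2,\mathbb R)$, which has real rank at least two. By the normal subgroup theorem [Ma, Chapter IV], every infinite normal subgroup of such a lattice has finite index. This applies to $\Gamma_q$. ∎

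### 7.2. Unipotent holonomy

In a chart, write $p'\sim p''$ if the two plaques lie on the same leaf.

**Definition.** A rational isotropic subspace $A\subset E$ is *realized at $q$* if there are a chart around $q$, with transversal $U$, and a rational lattice $\mathcal U\subset\operatorname{Sym}^2A$, such that
$$p'\sim p'+Sp'\qquad\text{whenever } S\in\mathcal U\text{ and } p',\,p'+Sp'\in U .$$

This property passes to smaller charts, is open in $q$, and is $G$-invariant.

**Lemma 7.3.** *Let $A$ be rational and isotropic, and let $S_1,\dots,S_n$ be rational elements spanning $\operatorname{Sym}^2A$. Suppose a chart around $q$ has transversal $U$ containing the ball of radius $\rho$ about $p$. Suppose that $\sum|S_ip|<\rho/2$, and that $p'\sim p'+S_ip'$ whenever both points lie in $U$. Then $A$ is realized at $q$.*

*Proof.* Let $U'$ be a ball about $p$, of radius less than $\rho/2$, on which $\sum|S_ip'|<\rho/2$. Let $S=\sum n_iS_i$ with $n_i\in\mathbb Z$, and suppose that $p'$ and $p'+Sp'$ lie in $U'$.

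Follow the points $p'+\sum\lfloor sn_i\rfloor S_ip'$ for $0\le s\le1$, changing one coefficient at a time. They stay within $\rho/2$ of the segment from $p'$ to $p'+Sp'$, hence in $U$. Since $S_iS_j=0$, each step is an application of some $1\pm S_i$. So $p'\sim p'+Sp'$. ∎

Suppose $q$ is as in Proposition 7.2. Then every rational isotropic $B\subset\Pi^\perp$ is realized at $q$. Indeed, choose $S_i$ spanning $\operatorname{Sym}^2B$ with $1+S_i\in\Gamma_q$. Holonomy along the corresponding loops gives $p'\sim p'+S_ip'$ near $p$. Since $S_ip=0$, Lemma 7.3 applies.

**Proposition 7.4.** *At every generic point, the realized three-dimensional subspaces are Zariski dense in the Grassmannian of isotropic three-dimensional subspaces of $E$.*

*Proof.* We first realize one such subspace somewhere. Take the chart and the class $\eta$ of Proposition 7.2. Choose a rational isotropic three-dimensional subspace $A$ containing $y=\pi\eta$.

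For $\xi_j$ in the dense set of that proposition, the plane $B_j=A\cap x_j^\perp$ is orthogonal to both $x_j$ and $y$. So it is realized near $(\xi_j,\eta)$. Choose $\xi_1$, then $\xi_2$ close to $\xi_1$, then $\xi_3$ close to $\xi_2$. We obtain three distinct planes $B_1,B_2,B_3$, all realized at $(\xi,\eta)$ for $\xi$ in a nonempty open set.

Choose $\xi$ in this set so that each $B_j\cap x^\perp$ is a line $\mathbb Rw_j$ of transcendental slope, relative to a rational basis of $B_j$. Take one chart around $(\xi,\eta)$ that works for all three planes, with lattices $\mathcal U_j$. Let its transversal contain the ball of radius $\rho$ about $p$.

The map $\operatorname{Sym}^2B_j\to B_j\times0$, $S\mapsto Sp$, is onto, with kernel $\mathbb Rw_j^2$. This line lies in no proper rational subspace. So $\mathcal U_j$ maps injectively onto a dense subgroup. A dense subgroup of a vector space is generated by its elements in any neighbourhood of $0$. Hence $\operatorname{Sym}^2B_j$ is spanned by three elements $S\in\mathcal U_j$ with $|Sp|<\rho/18$.

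A quadratic form on $A$ vanishing on three distinct planes is zero. So these nine elements span $\operatorname{Sym}^2A$. By Lemma 7.3, $A$ is realized at $(\xi,\eta)$.

Now fix $d\ge1$. Let $F_q\subset\operatorname{Sym}^d\bigwedge^3E$ be spanned by the $d$-th powers of the Plücker vectors of the three-dimensional subspaces realized at $q$. By Lemma 2.1(i), $F_q$ is nonzero and $\mathrm{Sp}(E)$-invariant at generic points. The group acts transitively on the isotropic Grassmannian. So a form of degree $d$ that vanishes on the realized subspaces vanishes on the whole Grassmannian. ∎

### 7.3. Proof of Proposition 5.1 when $k\ge3$

Among the good points of $\overline L$, choose one for which the field generated by the coordinates of $p$ has maximal transcendence degree over $\mathbb Q$. Move along its leaf to a generic point $q$. This does not change the field.

For each three-dimensional $A$ realized at $q$, the kernel of $S\mapsto Sp$ on $\operatorname{Sym}^2A$ is $\operatorname{Sym}^2(A\cap\Pi^\perp)$. Let $\mathfrak u_A\subset\operatorname{Sym}^2A$ be the smallest rational subspace containing this kernel. Let $\mathfrak l$ be the rational Lie algebra generated by all the $\mathfrak u_A$.

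*The algebra $\mathfrak l$ contains $\operatorname{Sym}^2\Pi^\perp$.* Otherwise some nonzero quadratic form $\beta$ on $\Pi^\perp$ vanishes on $A\cap\Pi^\perp$ for every realized $A$. Choose $w\in\Pi^\perp$ with $\beta(w)\ne0$. Since $k\ge3$, there are $e,f\in\Pi^\perp\cap w^\perp$ with $\langle e,f\rangle=a$. The space $\operatorname{span}(x+e,\,y-f,\,w)$ is isotropic and meets $\Pi^\perp$ in $\mathbb Rw$. So the isotropic three-dimensional spaces meeting $\Pi^\perp$ in a line on which $\beta\neq0$ form a nonempty Zariski open set. This contradicts Proposition 7.4.

Choose rational elements $S_1,\dots,S_n$, each in some $\mathfrak u_A$, that generate $\mathfrak l$. Allowing repetitions, we may assume that the polynomial map
$$g(t)=e^{t_nS_n}\cdots e^{t_1S_1}$$
has generic rank $\dim\mathfrak l$. Take one chart around $q$ that works for the finitely many $A$ involved. Let $t$ be small, with coordinates algebraically independent over $\mathbb Q(p)$. Put $p_0=p$ and $p_j=e^{t_jS_j}p_{j-1}$.

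**Claim.** *The plaque of $p_j$ lies in $\overline L$, and $p_j$ is conjugate to $p$ under $\operatorname{Aut}(\mathbb C/\overline{\mathbb Q})$.*

Assume this for $j-1$. Let $S_j\in\mathfrak u_A$, and let $\mathcal U$ be the lattice belonging to $A$. By conjugacy, $\mathfrak u_A$ is also the smallest rational subspace containing the kernel of $S\mapsto Sp_{j-1}$ on $\operatorname{Sym}^2A$. By Kronecker's theorem, the closure of the sum of $\mathcal U$ and this kernel contains $\mathfrak u_A$. So $p_j=p_{j-1}+t_jS_jp_{j-1}$ is a limit of points $p_{j-1}+Sp_{j-1}$ with $S\in\mathcal U$. Its plaque therefore lies in $\overline L$.

Any polynomial over $\overline{\mathbb Q}$ that vanishes at $p_j$ also vanishes at $p$, as one sees by specializing $t$ to $0$. The non-good points are described by such polynomials (§5), so $p_j$ is good. By maximality, the transcendence degree of $p_j$ is at most that of $p$. The prime ideal of $p_j$ is contained in that of $p$, so the two ideals are equal. This gives the conjugacy and proves the claim.

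Such parameters $t$ are dense near $0$, and $\overline L$ is closed. So the plaque of $g(t)p$ lies in $\overline L\subset Z$ for all small $t$. At some small $t$, the map $t\mapsto g(t)p$ has rank $\dim\mathfrak lp$. By Lemma 6.1 it is there a submersion to the transversal of $Z$. Hence $\overline L$ has interior in $Z$. ∎

This completes the proofs of Proposition 5.1 and Theorem A.

## 8. Proof of Corollary B

Part 1 is immediate from Theorem A. In part 2 we have $\overline L=N_a$, and $N_a=\overline{\mathrm{SL}(2,\mathbb R)\cdot L}$ by the definition of $N$.

For part 3 we use [EFW, Theorem 1.5]. All but finitely many invariant subvarieties of $\mathcal C$ have rank one and $[K:\mathbb Q]\le2$. All but finitely many of those with rank one and $[K:\mathbb Q]=2$ lie in a finite union of rank two invariant subvarieties. The latter are proper, because $\mathcal C$ has rank $g\ge3$. So there is a finite union $\mathcal V$ of proper invariant subvarieties containing every proper invariant subvariety, apart from those with rank one and $K=\mathbb Q$.

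Let $L\not\subset\mathcal V$. If $\Lambda$ is discrete, the absolute periods are locally constant on $\mathcal C_a^\Lambda$, so $L$ is a component of this closed set.

Otherwise $\overline{GL}=\mathcal C$. By Torelli's theorem, the Jacobian and the absolute periods cannot both be constant along a leaf of positive dimension. So $\mathcal C$ is not isotrivial, and case 2 of Theorem A applies. ∎
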